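\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Len}{Length}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{The existence of Hamiltonian volume minimizing Lagrangian tori in K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Oh asked for Lagrangian submanifolds of least volume in a Hamiltonian isotopy class. For a general K\"ahler metric, perturbation methods give only critical points, and direct minimization gives objects that may be singular. We show that every compact K\"ahler surface which has $b_1>0$ or is aspherical contains, whatever its metric, a continuum of smooth embedded Lagrangian tori that solve Oh's problem. They are thin tubes around shortest closed geodesics, and an explicit curvature integral decides which geodesics occur. In complex dimension at least three we prove a result in the opposite direction: for a generic K\"ahler metric on any compact K\"ahler manifold, the class of almost every small product torus has no smooth minimizer.
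\end{abstract}

\section{Introduction}

A compact Lagrangian $L$ in a K\"ahler manifold $(M,\om,g)$ is {\it Hamiltonian volume minimizing\/} if $\Vol\phi(L)\ge\Vol L$ for all Hamiltonian diffeomorphisms $\phi$. The problem of finding such Lagrangians was posed by Oh \cite{Oh1,Oh2} as a symplectic form of the isoperimetric problem. Its critical points are the {\it Hamiltonian stationary\/} Lagrangians.

Apart from calibrated submanifolds, the best known solutions depend on a large isometry group. They include $\R P^n\subset\C P^n$, by Kleiner and Oh \cite{Oh1}, and the product of equators in $S^2\times S^2$ \cite{IOS}. A recent preprint of Luo, Ma and Yin \cite{LMY} treats the Clifford torus in $\C P^2$. Lee and Yeon \cite{LY} point out that the corresponding statement in $\C^2$ would follow from their Willmore inequality if one knew that a smooth minimizer exists.

Two methods are available for a general metric. The first is perturbation. Joyce, Lee and Schoen \cite{JLS} transplanted rigid Hamiltonian stationary Lagrangians from $\C^n$ into small balls of any compact symplectic manifold. Y.-I. Lee \cite{Lee} showed that small tori of radii $(tr_1,\dots,tr_n)$ appear at the nondegenerate critical points of $\sum r_i^2R_{i\bar ii\bar i}$; see also Butscher and Corvino \cite{BC}. This method does not compare a solution with distant competitors. The second method is the direct minimization of Schoen and Wolfson \cite{SW} in complex dimension two. It is global, but its minimizers may have branch points, conical points and self-intersections.

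We give a range of classes in which the global minimizer has none of these defects.

\medskip
\noindent{\bf Corollary \ref{cor}} {\it Let $(M,\om,g)$ be a compact K\"ahler surface which has $b_1(M)>0$ or is aspherical. For each small $\ep>0$ there is a smooth embedded Lagrangian torus $L_\ep\subset M$ which is Hamiltonian volume minimizing. Different values of $\ep$ give different Hamiltonian isotopy classes.}
\medskip

No symmetry, curvature or genericity condition is imposed on $g$. To state the full result, fix a free homotopy class $\ka$ of loops in $M$, and let $D$ be the unit disc. A {\it $(\ka,\ep)$-tube\/} is a smooth map $f:S^1\times\pd D\to M$ with $f^*\om=0$ which extends over $S^1\times D$ in such a way that $S^1\times\{0\}$ represents $\ka$ and the discs $\{s\}\times D$ have symplectic area $\pi\ep^2$. Hamiltonian diffeomorphisms take $(\ka,\ep)$-tubes to $(\ka,\ep)$-tubes.

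Let $\Gamma_\ka\subset\R$ be the group generated by the numbers $\int_{\{s\}\times S^2}Z^*\om$, where $Z:S^1\times S^2\to M$ maps the first factor to a loop in $\ka$. Call $\ka$ {\it allowable\/} if it has infinite order in $\pi_1(M)$ and $\Gamma_\ka$ is discrete. By Lemma \ref{lef}, every class which is nonzero in $H_1(M;\R)$ is allowable. Let $\ell$ be the least length of a loop in $\ka$, and let $\G$ be the compact set of unit speed closed geodesics of length $\ell$ in $\ka$. For $\gamma\in\G$ put
\[
F(\gamma)=\int_0^\ell\Bigl(\tfrac12S(\gamma)-K(\dot\gamma)\Bigr)\,ds,
\]
where $S$ is the scalar curvature and $K$ the holomorphic sectional curvature.

\medskip
\noindent{\bf Theorem \ref{main}} {\it Let $\ka$ be an allowable class in a compact K\"ahler surface. For all small $\ep>0$ the least area $A(\ep)$ of a $(\ka,\ep)$-tube is attained by a smooth Hamiltonian stationary Lagrangian immersion $f_\ep$, and
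\[
A(\ep)=2\pi\ep\Bigl(\ell-\frac{\ep^2}{8}\max_{\G}F+o(\ep^2)\Bigr).
\]
As $\ep\to0$, the images of $f_\ep$ subconverge to geodesics which maximize $F$ on $\G$. If all geodesics in $\G$ are simple, then $f_\ep$ is an embedding for small $\ep$.}
\medskip

The proof uses the local theory of \cite{SW} together with the following observations.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item On a tube of small area, the shortest conformal direction has to be the meridian, because $\ka$ has infinite order. The symplectic area of the meridian then prevents collapse. Luo, Ma and Yin \cite{LMY} also apply a sharp Fourier estimate along the shortest conformal direction. They need Floer theory to identify that direction, while here the fundamental group suffices.
\item The upper and lower bounds for the area differ by $O(\ep^3)$. After rescaling by $\ep^{-1}$ the torus becomes very long, but its total excess still tends to zero. So it is close to a round cylinder near every point, and singularities are excluded.
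\end{itemize}

For hypersurfaces, Ye \cite{Ye} constructed small constant mean curvature spheres, and Mazzeo and Pacard \cite{MP} constructed constant mean curvature tubes around geodesics. Small isoperimetric regions concentrate at maxima of the scalar curvature \cite{Dr,Na}. Theorem \ref{main} is a Lagrangian counterpart of the last statement, with geodesics in place of points.

In higher dimensions, Viterbo \cite{Vi} and Iriyeh and Ono \cite{IO} used Chekanov's classification to show that most product tori in $\C^n$ are not minimizing. This leaves open whether some other Lagrangian minimizes in the same class. For the classes of the small tori studied in \cite{Lee}, we show that generically none does.

\medskip
\noindent{\bf Theorem \ref{non}} {\it Let $M$ be a compact K\"ahler manifold of complex dimension $n\ge3$. For a residual set of K\"ahler metrics in any K\"ahler class, the Hamiltonian isotopy class of almost every small product torus contains no Lagrangian of least volume.}
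\medskip

These results do not settle Oh's conjecture for the Clifford torus in dimension $n\ge3$. Theorem \ref{main} says nothing about simply connected surfaces.

Section 2 collects the tools and studies tori of small area. Section 3 contains the curvature expansions and the comparison tubes. Theorem \ref{main} is proved in \S4 and Theorem \ref{non} in \S5. A technical lemma on reparametrization is left to the Appendix.

\section{Notation and tori of small area}

\subsection{Weakly Lagrangian maps}

Until the end of \S4, $(M,\om,g)$ is a compact K\"ahler surface with $\om=g(J\cdot,\cdot)$. Tangent spaces are complex vector spaces via $J$. Constants $C$ depend only on $M$ and $\ka$.

For a unit vector $X$, we have $K(X)=\langle R(X,JX)JX,X\rangle$. Choose a unit vector $e\perp\C X$ and put
\[
B(X)=\langle R(X,e)e,X\rangle+\langle R(X,Je)Je,X\rangle .
\]
Computing the scalar curvature in the frame $X,JX,e,Je$ gives
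\begin{equation}\label{curv}
\Phi(X):=\tfrac12S-K(X)=K(e)+2B(X).
\end{equation}

A $W^{1,2}$ loop $\si$ of small length bounds a geodesic cone with vertex on $\si$. We write $\A(\si)$ for the symplectic area of this cone. It is the integral over $\si$ of a local primitive of $\om$, so it is continuous under weak $W^{1,2}$ convergence.

A $W^{1,2}$ map $f$ from a surface to $M$ is {\it weakly Lagrangian\/} if $f^*\om=0$ almost everywhere. Its energy is $E(f)=\frac12\int|df|^2\ge\Area(f)$, with equality exactly when $f$ is weakly conformal. Smooth maps are dense in $W^{1,2}$ \cite{SU}. A $W^{1,2}$ map induces a homomorphism of fundamental groups, up to conjugacy, and this is preserved under weak convergence \cite{SY}.

We use three results of Schoen and Wolfson. The second is based on Allcock's isoperimetric inequality \cite{Al}. The third is their regularity theorem for minimizers close to a linear conformal map, applied on small discs.

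\begin{thm}[{\cite[\S2, \S4]{SW}}]\label{sw}\quad
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[\rm(i)] A weak $W^{1,2}$ limit of weakly Lagrangian maps is weakly Lagrangian.
\item[\rm(ii)] A $W^{1,2}$ loop $\si$ of sufficiently small length with $\A(\si)=0$ is the boundary value of a weakly Lagrangian disc of area at most $C\Len(\si)^2$.
\item[\rm(iii)] Let $g_j$ be K\"ahler metrics for the standard symplectic form on an open ball $U\subset\C^2$, converging smoothly to the Euclidean metric. Let $u_j:D\to U$ be weakly Lagrangian, weakly conformal for $g_j$, and of least $g_j$-area among weakly Lagrangian maps with the same boundary values. Suppose $u_j$ converges uniformly and strongly in $W^{1,2}$ to a smooth conformal immersion into $U$. Then on any smaller disc $u_j$ is smooth for large $j$, and the convergence holds in $C^1$.
\end{itemize}
\end{thm}

\subsection{Tori of small area}

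\begin{lem}\label{lef}
If $\ka$ is nonzero in $H_1(M;\R)$, then it is allowable.
\end{lem}
\begin{proof}
Clearly $\ka$ has infinite order. By the hard Lefschetz theorem, $\eta\mapsto\eta\cup[\om]$ is an isomorphism $H^1(M;\R)\to H^3(M;\R)$. So there is a unique $\zeta\in H_3(M;\R)$ with $\langle\eta\cup[\om],\zeta\rangle=\eta(\ka)$ for all $\eta$, and $\zeta\ne0$.

Let $Z:S^1\times S^2\to M$ have its first factor in $\ka$ and spheres of symplectic area $t$. Then $\langle\eta\cup[\om],[Z]\rangle=t\,\eta(\ka)$, so $[Z]=t\zeta$. The numbers $t$ for which $t\zeta$ is integral form a discrete group, and this group contains $\Gamma_\ka$.
\end{proof}

From now on $\ka$ is allowable. Choose $\delta_1>0$ such that $\Gamma_\ka\cap(-2\delta_1,2\delta_1)=\{0\}$ and every smooth map $S^2\to M$ of area less than $3\delta_1$ is null-homotopic. The latter is possible by the Federer--Fleming deformation \cite{FF}: a sphere of small area can be pushed into the $2$-skeleton of a triangulation so as to miss a point of every $2$-cell, and from there into the $1$-skeleton. By approximation, a $W^{1,2}$ sphere of area less than $3\delta_1$ has symplectic area zero, and it is null-homotopic if it is continuous.

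Choose $\ell_0>0$ so that loops of length less than $\ell_0$ are covered by Theorem \ref{sw}(ii) and have cones of area less than $\delta_1$. We call such $W^{1,2}$ loops {\it short}. Put $\delta_0=\min(\delta_1,\ell_0^2/4\pi)$, and assume $\pi\ep^2<\delta_1$.

Every conformal torus with a chosen meridian class has the form
\[
\Sigma=(\R\times\R/2\pi\Z)\big/\bigl((s,\theta)\sim(s+T,\theta+\tau)\bigr),\qquad T>0,\quad 0\le\tau\le2\pi .
\]
The {\it meridians\/} of $f:\Sigma\to M$ are the loops $\si_s=f(s,\cdot)$. We say that $f\in W^{1,2}(\Sigma,M)$ has {\it type\/} $\ka$ if it sends the meridian class to the trivial class, and a curve going once around in the positive $s$-direction to $\ka$.

\begin{lem}\label{small}
Let $f\in W^{1,2}(\Sigma,M)$ have type $\ka$.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[\rm(i)] If $E(f)<\delta_0$, then $T>5$, and $\si_s$ is short for all $s\in[0,T]$ outside a set of measure less than $1$.
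\item[\rm(ii)] If $f$ is continuous, $\Area(f)<\delta_0$ and $\si_s$ is short, then $f$ extends over the solid torus, with the cone on $\si_s$ as a meridian disc.
\end{itemize}
\end{lem}
\begin{proof}
(i) To bound $T$ we may assume that $f$ is smooth. A shortest vector $\lambda$ of the lattice of $\Sigma$ satisfies $|\lambda|^2\le\frac2{\sqrt3}\,2\pi T$. The images of the closed straight lines in the direction $\lambda$ have mean square length at most
\[
|\lambda|^2\,\frac{2E(f)}{2\pi T}\le\frac4{\sqrt3}E(f)<\ell_0^2 .
\]
So one of them is contractible. Since $\ka$ has infinite order, $\lambda=(0,\pm2\pi)$, and hence $T\ge\sqrt3\pi>5$. The second assertion follows from $\int_0^T\Len(\si_s)^2ds\le4\pi E(f)<\ell_0^2$.

(ii) Cut $\Sigma$ along the meridian and close both ends with the cone. The resulting sphere has area less than $3\delta_1$, so it extends over a ball. Gluing the two caps together gives the extension.
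\end{proof}

\begin{lem}\label{qc}
Let $f:\Sigma\to M$ be weakly Lagrangian of type $\ka$ with $\Area(f)<\delta_0$. Let $\phi:\Sigma'\to\Sigma$ be a quasiconformal homeomorphism preserving the orientation and the meridian class. Then $f\circ\phi$ is weakly Lagrangian of type $\ka$ and has the same area as $f$. If $\si'_{s'}$ denote its meridians, then $\A(\si_s)=\A(\si'_{s'})$ for almost all $s$ and almost all $s'$ such that both loops are short.
\end{lem}

The proof is in the Appendix. Taking $\phi=\mathrm{id}$ shows that almost all short meridians of $f$ have the same value of $\A$.

\begin{dfn}
A map $f:\Sigma\to M$ is {\it $\ep$-admissible\/} if it is weakly Lagrangian of type $\ka$, has area less than $\delta_0$, and for a set of $s$ of positive measure $\si_s$ is short with $\A(\si_s)=\pi\ep^2$.
\end{dfn}

\begin{lem}\label{equiv}
A smooth $\ep$-admissible map is a $(\ka,\ep)$-tube. Conversely, a $(\ka,\ep)$-tube of area less than $\delta_0$ is $\ep$-admissible after a smooth reparametrization.
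\end{lem}
\begin{proof}
The first statement follows from Lemma \ref{small}(ii). For the second, uniformize the sum of $f^*g$ and a small multiple of a fixed metric. This gives a parametrization with $E(f)<\delta_0$.

By Lemma \ref{small} there are short meridians, and the cone on each is a meridian disc of some extension of $f$. Glue this extension to the one in the definition of a tube. We obtain a map of $S^1\times S^2$, so $\A(\si_s)-\pi\ep^2\in\Gamma_\ka$. This number has absolute value less than $2\delta_1$, and so it is zero.
\end{proof}

\section{Model tubes with estimates}

For a loop $v=\sum_kv_ke^{ik\theta}$ in a Hermitian vector space, put
\begin{equation}\label{wirt}
q(v)=\int_0^{2\pi}\bigl(|\dot v|^2-\om(v,\dot v)\bigr)d\theta=2\pi\sum_k(k^2-k)|v_k|^2\ge0 .
\end{equation}
Equality holds exactly for $v=v_0+v_1e^{i\theta}$.

\begin{lem}\label{loop}
Let $\ep$ be small.
\begin{itemize}
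\setlength{\itemsep}{0pt}
\item[\rm(i)] If a $W^{1,2}$ loop $\si$ is not short, or is short with $\A(\si)=\pi\ep^2$, then
\[
\Bigl(\frac1{2\pi}\int|\dot\si|^2d\theta\Bigr)^{1/2}\ge\ep-C\ep^3.
\]
\item[\rm(ii)] If $\si=\exp_p(\ep v)$, with $v$ in a bounded subset of $C^1(S^1,T_pM)$, then
\begin{equation}\label{mer}
\int|\dot\si|^2d\theta-2\A(\si)=\ep^2q(v)+\ep^4Q_p(v)+O(\ep^5).
\end{equation}
Here $Q_p$ is a continuous quartic form on $C^1(S^1,T_pM)$, bounded uniformly in $p$, and $Q_p(e^{i\theta}e)=-\frac\pi2K(e)$ for every unit vector $e$.
\end{itemize}
\end{lem}
\begin{proof}
Use geodesic normal coordinates at $p$. As $g$, $J$ and $\om$ are parallel, their Taylor expansions have no linear terms. So the radial primitive of $\om$ is $\frac12\om_p(x,dx)$, plus a form with cubic coefficients, plus $O(|x|^4)$.

In (i) we may assume $\int|\dot\si|^2\le2\pi\ep^2$, so that $\si$ is short. Taking $p$ on $\si$, we get $\int|\dot\si|^2-2\A(\si)\ge-C\ep^4$ from \eqref{wirt}. This proves (i). The same expansions give \eqref{mer}.

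To evaluate $Q_p$, consider the surface $\exp_p(\C e)$. Its Gauss curvature at $p$ is $K=K(e)$. Its K\"ahler angle is $O(|x|^2)$, so $\om$ restricts to $1+O(|x|^4)$ times its area form. For its geodesic circle of radius $\ep$,
\[
\int|\dot\si|^2=2\pi\ep^2\Bigl(1-\frac{K\ep^2}3\Bigr)+O(\ep^5),\qquad
2\A(\si)=2\pi\ep^2\Bigl(1-\frac{K\ep^2}{12}\Bigr)+O(\ep^5).
\]
The difference is $-\frac\pi2K\ep^4+O(\ep^5)$.
\end{proof}

We also need the derivative along a tube. Let $f(s,\theta)=\exp_{c(s)}w(s,\theta)$ with $w$ small. Then $\pd_sf$ is the value at time $1$ of the Jacobi field with initial data $(c',\nabla_sw)$. Writing $N=|c'|+|\nabla_sw|$, the Jacobi equation gives
\begin{equation}\label{long}
|\pd_sf|^2=|c'+\nabla_sw|^2-\langle R(c',w)w,c'\rangle+O\bigl(|w|^2|\nabla_sw|N+|w|^3N^2\bigr).
\end{equation}
For unit vectors $X$ and $e\perp\C X$, the average of $\langle R(X,e^{i\theta}e)e^{i\theta}e,X\rangle$ over $\theta$ is $\frac12B(X)$.

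\begin{prop}\label{model}
For each $\gamma\in\G$ and all small $\ep$ there is a $(\ka,\ep)$-tube of area at most $2\pi\ep\bigl(\ell-\frac18\ep^2F(\gamma)+O(\ep^3)\bigr)$.
\end{prop}
\begin{proof}
Let $e(s)$, $s\in\R$, be a parallel unit field along $\gamma$ orthogonal to $\C\dot\gamma$. Put
\[
\Psi(s,y,z)=\exp_{\gamma(s)}\bigl(yJ\dot\gamma(s)+z\,e(s)\bigr),\qquad (s,y,z)\in\R\times\R\times\C .
\]
Since $e(s+\ell)$ is a constant unit multiple of $e(s)$, both $\Psi$ and $\om_0=ds\wedge dy+\frac i2dz\wedge d\bar z$ descend to the normal bundle of $\gamma$.

The Christoffel symbols of these Fermi coordinates vanish on the zero section. Hence $\Psi^*\om-\om_0=O(r^2)$, where $r^2=y^2+|z|^2$. Radial integration in the fibres gives a primitive of this difference which is $O(r^3)$. Moser's method then gives a diffeomorphism $\psi=\mathrm{id}+O(r^3)$ near the zero section with $(\Psi\circ\psi)^*\om=\om_0$.

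The restriction $f$ of $\Psi\circ\psi$ to the torus $\{y=0,\ |z|=\ep\}$ is a $(\ka,\ep)$-tube. It has the form $f=\exp_{\gamma(s)}(\ep v)$, where $v=e^{i\theta}e(s)+O(\ep^2)$ in $C^1$. In particular $q(v)=O(\ep^4)$. By \eqref{mer} and \eqref{long},
\begin{align*}
\int|\pd_\theta f|^2d\theta&=2\pi\ep^2\bigl(1-\tfrac14\ep^2K(e)+O(\ep^3)\bigr),\\
\int|\pd_sf|^2d\theta&=2\pi\bigl(1-\tfrac12\ep^2B(\dot\gamma)+O(\ep^3)\bigr).
\end{align*}
The area is at most the integral over $s$ of the geometric mean of these two quantities. Now use \eqref{curv}.
\end{proof}

\section{Minimization}

Let $A_w(\ep)$ be the infimum of the area over all $\ep$-admissible maps on all tori $\Sigma$. By Proposition \ref{model} and Lemma \ref{equiv},
\begin{equation}\label{upper}
A_w(\ep)\le A(\ep)\le2\pi\ep\bigl(\ell-\tfrac18\ep^2\max_\G F+O(\ep^3)\bigr).
\end{equation}
We take $\ep$ so small that the right side is less than $\delta_0$.

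\begin{prop}\label{exist}
The infimum $A_w(\ep)$ is attained by a weakly conformal map $f_\ep$. On each disc of radius at most $1$, it has least area among weakly Lagrangian maps with the same boundary values. There is $\beta>0$, independent of $\ep$, such that for $|x-y|\le\frac14$,
\begin{equation}\label{holder}
\dist\bigl(f_\ep(x),f_\ep(y)\bigr)\le C|x-y|^\beta\,E\bigl(f_\ep|_{D_1(x)}\bigr)^{1/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $f$ be admissible and $\eta>0$. The tensor
\[
h=f^*g+\eta|df|^2(ds^2+d\theta^2)
\]
defines a measurable conformal structure of bounded dilatation; we use the flat structure where $df=0$. By \cite{AB} it is uniformized by a quasiconformal map $\phi:\Sigma'\to\Sigma$. Since $f^*g\le h$, the energy of $f\circ\phi$ is at most the area of $h$, which tends to $\Area(f)$ as $\eta\to0$. For small $\eta$ the map $f\circ\phi$ is admissible, by Lemmas \ref{small}(i) and \ref{qc}. So there are admissible maps $f_j:\Sigma_j\to M$ with $E(f_j)\to A_w(\ep)$.

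Lemma \ref{small}(i) gives $T_j>5$, and Lemma \ref{loop}(i) gives $\ep^2T_j\le CE(f_j)$. Passing to a subsequence, $\Sigma_j\to\Sigma$. Identify these tori by linear maps preserving the meridians. A further subsequence converges weakly to a map $f_\ep$, which has type $\ka$ and is weakly Lagrangian by Theorem \ref{sw}(i).

By Fatou's lemma, $\liminf_j\int|\pd_\theta f_j|^2d\theta<\ell_0^2/2\pi$ for a set of $s$ of positive measure. For almost all such $s$, a subsequence of $f_j(s,\cdot)$ consists of short loops with $\A=\pi\ep^2$ and converges weakly to $f_\ep(s,\cdot)$. So $f_\ep$ is admissible, and
\[
A_w(\ep)\le\Area(f_\ep)\le E(f_\ep)\le A_w(\ep).
\]
Thus $f_\ep$ is a weakly conformal minimizer.

By Lemma \ref{small}(i), a disc of radius at most $1$ misses a set of short meridians of positive measure. A weakly Lagrangian replacement on such a disc which lowers the area would therefore be admissible. This proves the local minimizing property.

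For \eqref{holder} we follow the usual argument, as in \cite{SW}. Let $E(r)$ be the energy on a disc of radius $r\le1$, and let $\si$ be the boundary loop. If $\si$ is short, the disc and the cone form a sphere of area less than $3\delta_1$. So $\A(\si)=0$, and Theorem \ref{sw}(ii) gives $E(r)\le C\Len(\si)^2$. If $\si$ is not short, the same bound holds since $E(r)<\delta_0$. Hence $E(r)\le CrE'(r)$ for almost all $r$, and Morrey's growth lemma gives \eqref{holder}.
\end{proof}

Write $f=f_\ep$ and, using conformality, define $\rho(s)\ge0$ by
\[
\rho(s)^2=\frac1{2\pi}\int|\pd_\theta f|^2d\theta=\frac1{2\pi}\int|\pd_sf|^2d\theta .
\]
Then $A_w(\ep)=2\pi\int_0^T\rho^2ds$. By Lemma \ref{loop}(i), $\rho\ge\ep':=\ep-C\ep^3$ almost everywhere.

Let $d(s)$ be the diameter of $\si_s$. By \eqref{upper} and \eqref{holder}, $d\le C\sqrt\ep$. So $\si_s$ has a Riemannian centre of mass $c(s)$ \cite{Ka}, determined by
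\begin{equation}\label{centre}
f(s,\theta)=\exp_{c(s)}w(s,\theta),\qquad\int w(s,\theta)\,d\theta=0 .
\end{equation}
The curve $c:\R/T\Z\to M$ is absolutely continuous and lies in $\ka$. The derivative of $\exp_p^{-1}x$ in $p$ is $-\mathrm{id}+O(\dist(p,x)^2)$, and its derivative in $x$ has norm $1+O(\dist(p,x)^2)$. Differentiating \eqref{centre} therefore gives
\begin{equation}\label{speed}
|c'|\le(1+Cd^2)\rho .
\end{equation}

\begin{lem}\label{excess}
We have
\[
\int_0^T\rho(\rho-\ep')\,ds\le C\ep^3,\qquad
\int_0^T\bigl|\rho-|c'|\bigr|\,ds\le C\ep^2,\qquad
\ell\le\Len(c)\le\ell+C\ep^2 .
\]
If an arc of $c$ is shorter than the injectivity radius, its length exceeds the distance between its ends by at most $C\ep^2$.
\end{lem}
\begin{proof}
Put $X=\int\rho(\rho-\ep')\ge0$. By \eqref{upper},
\begin{equation}\label{e1}
\ep'\int\rho+X\le\ep\ell+C\ep^3 ,
\end{equation}
so $\int\rho\le\ell+C\ep^2$. As $d\le\min(\pi\rho,1)$, we have $d^2\le C\ep^2+C(\rho-\ep')$. Hence $\int\rho d^2\le C\ep^2+CX$. By \eqref{speed},
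\begin{equation}\label{e2}
\ell\le\int|c'|\le\int(1+Cd^2)\rho\le\int\rho+C\ep^2+CX .
\end{equation}
Substituting the resulting lower bound for $\int\rho$ in \eqref{e1} gives $X\le C\ep^3+C\ep X$. So $X\le C\ep^3$.

All terms of \eqref{e2} now lie within $C\ep^2$ of $\ell$. The function $(1+Cd^2)\rho$ dominates both $\rho$ and $|c'|$, and its integral exceeds theirs by at most $C\ep^2$. This gives the second estimate. Finally, replacing an arc as in the statement by the shortest geodesic between its ends produces a loop in $\ka$, which has length at least $\ell$.
\end{proof}

\begin{prop}\label{blow}
For small $\ep$, the map $f_\ep$ is a smooth immersion. Moreover, let $\ep_j\to0$ and let $s_j$ be arbitrary. Express $f_{\ep_j}(s_j+s,\theta)$ in Darboux coordinates centred at $c(s_j)$ and unitary at that point, and multiply by $\ep_j^{-1}$. Then a subsequence of the resulting maps $u_j$ converges in $C^1_{\rm loc}(\R\times S^1)$ to
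\begin{equation}\label{cyl}
u(s,\theta)=s\,e_1+e^{i\theta}e_2,
\end{equation}
where $e_1,e_2$ is a unitary basis of $\C^2$.
\end{prop}
\begin{proof}
We take the Darboux charts from a compact family, as in \cite{JLS,Lee}, so that the rescaled metrics converge smoothly to the Euclidean one. Let $I$ be a bounded interval. By Lemma \ref{excess}, on $s_j+I$ we have $\rho/\ep_j\to1$ in $L^2$ and $|c'|/\ep_j\to1$ in $L^1$. So the rescaled energy on $I\times S^1$ tends to $2\pi|I|$.

By \eqref{holder}, a subsequence of $u_j$ converges locally uniformly and weakly in $W^{1,2}_{\rm loc}$ to a map $u:\R\times S^1\to\C^2$. The rescaled centres of mass converge to the mean $\bar u(s)$ of $u(s,\cdot)$, and $\bar u(0)=0$.

The last statement of Lemma \ref{excess} gives $|\bar u(s)-\bar u(s')|=|s-s'|$. Thus $\bar u(s)=se_1$ for a unit vector $e_1$, and $\int|\pd_su|^2d\theta\ge2\pi$ for almost all $s$. By Fatou's lemma, as in Proposition \ref{exist}, almost every loop $u(s,\cdot)$ encloses symplectic area $\pi$. So $\int|\pd_\theta u|^2d\theta\ge2\pi$ by \eqref{wirt}.

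The energy of $u$ on $I\times S^1$ is therefore at least $2\pi|I|$. It follows that the convergence is strong and that both inequalities are equalities. Hence $\pd_su=e_1$ and $u=se_1+e^{i\theta}e_2$ with $|e_2|=1$. Strong convergence preserves conformality, so $\langle e_1,ie^{i\theta}e_2\rangle=0$ for all $\theta$. Thus $e_1,e_2$ is unitary.

By Theorem \ref{sw}(iii), $u_j$ is smooth on any given compact set for large $j$, and converges in $C^1$. Since the $s_j$ were arbitrary, $f_\ep$ is a smooth immersion for all small $\ep$.
\end{proof}

\begin{thm}\label{main}
Let $\ka$ be an allowable class in a compact K\"ahler surface. For all small $\ep>0$ the least area $A(\ep)$ of a $(\ka,\ep)$-tube is attained by a smooth Hamiltonian stationary Lagrangian immersion $f_\ep$, and
\[
A(\ep)=2\pi\ep\Bigl(\ell-\frac{\ep^2}{8}\max_{\G}F+o(\ep^2)\Bigr).
\]
As $\ep\to0$, the images of $f_\ep$ subconverge to geodesics which maximize $F$ on $\G$. If all geodesics in $\G$ are simple, then $f_\ep$ is an embedding for small $\ep$.
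\end{thm}
\begin{proof}
By Proposition \ref{blow} and Lemma \ref{equiv}, $f_\ep$ is a $(\ka,\ep)$-tube. So $A(\ep)=A_w(\ep)$, and $f_\ep$ attains this value. Hamiltonian deformations of the immersion are again $(\ka,\ep)$-tubes, so $f_\ep$ is Hamiltonian stationary.

We next compute the area. In the notation of \eqref{centre}, Proposition \ref{blow} shows that, uniformly in $s$,
\[
|c'|=\ep(1+o(1)),\qquad\nabla_sw=o(\ep),\qquad
\|\ep^{-1}w(s,\cdot)-e^{i\theta}e(s)\|_{C^1}=o(1),
\]
for suitable unit vectors $e(s)\perp\C c'(s)$. Put $Y=c'/|c'|$. From \eqref{mer} and $q\ge0$ we get
\[
\rho^2\ge\ep^2\bigl(1-\tfrac14\ep^2K(e)+o(\ep^2)\bigr).
\]
By \eqref{centre}, $\int\nabla_sw\,d\theta=0$. So averaging \eqref{long} over $\theta$ gives
\[
\rho^2\ge|c'|^2\bigl(1-\tfrac12\ep^2B(Y)+o(\ep^2)\bigr).
\]
Take the geometric mean, integrate over $s$, and use \eqref{curv} and $\Len(c)\ge\ell$:
\begin{equation}\label{lower}
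A(\ep)\ge2\pi\ep\Bigl(\ell-\frac{\ep^2}8\int_0^T\Phi(Y)\,|c'|\,ds+o(\ep^2)\Bigr).
\end{equation}

Parametrize the curves $c$ on $\R/\ell\Z$ with constant speed. Their lengths tend to $\ell$. So any sequence of them with $\ep\to0$ has a subsequence converging uniformly to some $\gamma\in\G$. The energies also converge, so the convergence is strong in $W^{1,2}$. The integral in \eqref{lower} therefore tends to $F(\gamma)$. Comparison with \eqref{upper} shows that $F(\gamma)=\max_\G F$ and proves the expansion. The images converge to $\gamma$ because $w\to0$.

Suppose finally that all geodesics in $\G$ are simple, and that $f_{\ep_j}$ takes the same value at distinct points $(s_j,\theta_j)$ and $(s_j',\theta_j')$, where $\ep_j\to0$. Then $\dist(c(s_j),c(s_j'))\le C\ep_j$. We may assume that the centre curves converge to a simple geodesic. So one of the two arcs of $c$ between these points has length tending to zero. By Lemma \ref{excess} its length is at most $C\ep_j$. Hence, for suitable lifts, $|s_j-s_j'|\le C$. But \eqref{cyl} is an embedding, so by $C^1$ convergence $u_j$ is injective on $[-C,C]\times S^1$ for large $j$. This is a contradiction.
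\end{proof}

\begin{cor}\label{cor}
Let $(M,\om,g)$ be a compact K\"ahler surface which has $b_1(M)>0$ or is aspherical. For each small $\ep>0$ there is a smooth embedded Lagrangian torus $L_\ep\subset M$ which is Hamiltonian volume minimizing. Different values of $\ep$ give different Hamiltonian isotopy classes.
\end{cor}
\begin{proof}
If $b_1>0$, let $\ka$ be the class of a shortest loop which is nonzero in $H_1(M;\R)$. It is allowable by Lemma \ref{lef}. If $M$ is aspherical, let $\ka$ be the class of a shortest noncontractible loop. It is allowable because $\pi_1(M)$ is torsion free and $\pi_2(M)=0$.

A geodesic in $\G$ with a double point would split into two shorter loops. One of them would be nonzero in $H_1(M;\R)$ in the first case, and noncontractible in the second. So all geodesics in $\G$ are simple. Let $L_\ep$ be the image of $f_\ep$. Its Hamiltonian images are $(\ka,\ep)$-tubes, so it is Hamiltonian volume minimizing.

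A Hamiltonian diffeomorphism from $L_\ep$ to $L_{\tilde\ep}$ preserves the meridian class up to sign, since this class generates the kernel of the map to $\pi_1(M)$. Gluing the two solid tori shows that one of the numbers $\pi\ep^2\pm\pi\tilde\ep^2$ lies in $\Gamma_\ka$. Hence $\ep=\tilde\ep$.
\end{proof}

\section{A different picture in higher dimensions}

Let $(M,\om)$ now be a compact K\"ahler manifold of complex dimension $n\ge3$. Let $\mathcal K$ be the space of K\"ahler forms in the class $[\om]$. With the $C^\infty$ topology it is a Baire space. Fix $\delta>0$ and a symplectic embedding into $(M,\om)$ of the closed ball $\{\pi|z|^2\le(n+1)\delta\}$. For $a\in(0,\delta)^n$ this ball contains the product torus
\[
T(a)=\{z\in\C^n:\pi|z_j|^2=a_j,\ j=1,\dots,n\}.
\]

For $\om'\in\mathcal K$, Moser's method transports the embedding to $(M,\om')$. The result is well defined up to symplectic isotopy, since $\mathcal K$ is convex. Symplectic isotopies of balls extend to Hamiltonian isotopies. So $T(a)$ determines a Hamiltonian isotopy class $\mathcal C_{\om'}(a)$ in $(M,\om')$. After permuting coordinates, we may assume that $a_1$ is the least entry of $a$.

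We use a theorem of Chekanov and Schlenk \cite[Th.~1.1]{CS}. Suppose that $a$ and $a'$ have the same least entry $t$, occurring equally often, and that the numbers $a_j-t$ generate the same subgroup of $\R$ as the numbers $a_j'-t$. Then $T(a)$ and $T(a')$ are Hamiltonian isotopic in any centred ball of capacity at least $t+\max(\sum a_j,\sum a_j')$. Our ball is large enough for this.

\begin{thm}\label{non}
There is a residual set of $\om'\in\mathcal K$ with the following property. For almost every $a_1\in(0,\delta)$, and then for almost every $(a_2,\dots,a_n)\in(a_1,\delta)^{n-1}$, the infimum of the volume on $\mathcal C_{\om'}(a)$ is not attained.
\end{thm}

We show that almost all classes with a given $a_1$ have the same infimum, and that generically at most one Lagrangian attains it. The second step follows an idea of Ma\~n\'e \cite{Ma}.

\begin{proof}
Let $V(a,\om')$ be the infimum in question, and put
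\[
m_t(\om')=\inf\bigl\{V(a,\om'):a_1=t,\ t<a_2,\dots,a_n<\delta\bigr\}.
\]
As infima of continuous functions, $V$ is upper semicontinuous in $a$ and $m_t$ is upper semicontinuous in $t$.

The action of ${\rm SL}(n-1,\Z)$ on $\R^{n-1}$ is ergodic \cite{Mo}, so almost every orbit is dense. Suppose that $a_1=t$ and that the orbit of $(a_2-t,\dots,a_n-t)$ is dense. By \cite{CS}, the vectors $a'$ with $\mathcal C_{\om'}(a')=\mathcal C_{\om'}(a)$ are then dense in $\{t\}\times(t,\delta)^{n-1}$. Upper semicontinuity gives
\begin{equation}\label{same}
V(a,\om')=m_t(\om').
\end{equation}

For $u\in C^\infty(M)$ put $\om_s=\om'+s\,i\pd\bar\pd u$. Pull back the metric of $\om_s$ by the Moser isotopy, whose vector field vanishes wherever $du$ does. This gives a smooth family of metrics $g_s$, and $m_t(\om_s)$ is the infimum of $\Vol_{g_s}(L)$ over a set of Lagrangians independent of $s$. Only Lagrangians of bounded volume matter, and $|\pd_s^2\Vol_{g_s}(L)|\le C\Vol_{g_0}(L)$. So $m_t(\om_s)-Cs^2$ is concave for small $s$. Here $C$ depends on $u$, and is uniform in $t$ and locally uniform in $\om'$. The same comparison shows that $m_t$ is locally Lipschitz in the $C^3$ norm of the K\"ahler potential, uniformly in $t$.

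Consequently the limit
\[
j_t(\om',u)=\lim_{s\downarrow0}\frac{2m_t(\om')-m_t(\om_s)-m_t(\om_{-s})}{s}\ge0
\]
exists and is continuous in $u$. By dominated convergence, $j=\int_0^\delta j_t\,dt$ is the corresponding limit for $m=\int_0^\delta m_t\,dt$.

Fix $u$. By concavity, $j(\cdot,u)$ is locally the infimum over small $s>0$ of the difference quotient for $m$ plus $2Cs$. So it is upper semicontinuous on $\mathcal K$. It vanishes outside a countable set on each line in the direction $i\pd\bar\pd u$. Its zero set is therefore a dense $G_\delta$. Intersect these sets over a countable dense family of functions $u$. For $\om'$ in the resulting residual set and for almost all $t$,
\begin{equation}\label{jump}
j_t(\om',u)=0\quad\text{for all }u\in C^\infty(M).
\end{equation}

Fix such $\om'$ and $t$. Suppose that two different Lagrangians $L$ and $L'$, taken from the classes defining $m_t$, both have volume $m_t(\om')$. Choose a point of $L\setminus L'$, and a bump function $\chi\ge0$ supported in a small ball around it which misses $L'$. Put $u=\chi\dist(\cdot,L)^2$.

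Then $du=0$ along $L\cup L'$. So the Moser isotopy fixes $L$ and $L'$, and both are competitors for $m_t(\om_s)$. The volume of $L'$ does not depend on $s$. For $X$ tangent to $L$, the number $i\pd\bar\pd u(X,JX)$ is a fixed positive multiple of $\chi|X|^2$, so the volume of $L$ has derivative $b>0$ at $s=0$. Hence
\[
m_t(\om_s)\le m_t(\om')+\min(0,bs)+O(s^2).
\]
This gives $j_t(\om',u)\ge b$, contradicting \eqref{jump}.

So at most one Lagrangian $L$ attains $m_t(\om')$. It lies in $\mathcal C_{\om'}(a)$ for only countably many $a$, because each $a_j$ must be the symplectic area of a class in $H_2(M,L;\Z)$. Together with \eqref{same}, this proves the theorem.
\end{proof}

\appendix
\section*{Appendix}

We prove Lemma \ref{qc}. Composition with a quasiconformal map preserves $W^{1,2}$, changes the Dirichlet integral by a bounded factor, and obeys the chain rule and the change of variables formula. So $f\circ\phi$ is weakly Lagrangian and has the same area as $f$.

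Embed $M$ in a Euclidean space, and choose smooth maps $f_j\to f$ in $W^{1,2}$. For large $j$ they have type $\ka$ and area less than $\delta_0$, and $\int|f_j^*\om|\to0$. The maps $f_j\circ\phi$ are continuous, have type $\ka$, and converge to $f\circ\phi$ in $W^{1,2}$. So $f\circ\phi$ has type $\ka$.

After passing to a subsequence, for almost all $s$ and almost all $s'$ we have
\[
f_j(s,\cdot)\to\si_s,\qquad f_j\circ\phi(s',\cdot)\to\si'_{s'}\quad\text{in }W^{1,2}(S^1),
\]
and $\phi(s',\cdot)$ is a rectifiable Jordan curve. Fix such $s$ and $s'$, and assume that $\si_s$ and $\si'_{s'}$ are short. The approximating loops are then short for large $j$.

The curves $\{s\}\times S^1$ and $\phi(s',\cdot)$ lift to homotopic Jordan curves in the cylinder $\R\times S^1$. Their difference bounds a compactly supported chain there with multiplicities $0$ and $\pm1$. Its projection $P$ to $\Sigma$ has bounded multiplicity, so $\int_Pf_j^*\om\to0$.

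Apply Lemma \ref{small}(ii) to $f_j$ and to $f_j\circ\phi$. Since $\phi$ extends to a homeomorphism of solid tori, we obtain two extensions of $f_j$. They glue to a map $S^1\times S^2\to M$. Its sphere class is represented by the two cones together with the image of $P$. With the appropriate orientation of $P$, this means that
\[
\A\bigl(f_j(s,\cdot)\bigr)-\A\bigl(f_j\circ\phi(s',\cdot)\bigr)+\int_Pf_j^*\om\in\Gamma_\ka .
\]
As $\Gamma_\ka$ is closed, letting $j\to\infty$ gives $\A(\si_s)-\A(\si'_{s'})\in\Gamma_\ka$. This difference has absolute value less than $2\delta_1$, so it is zero. \qed

\end{document}
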